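\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Szeg\H{o}'s Inequality on Measurable Sets\\ and Sum Rules of Arbitrary Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the Verblunsky coefficients $\alpha$ of a measure on the unit circle by the integral of the logarithm of its density $w$ over an arbitrary measurable set. The bound contains both Szeg\H{o}'s inequality and Rakhmanov's theorem, and gives the sharp decay of $\alpha$ in the range between them. For instance, $\log w\in L^q$ with $0<q<1$ implies $\alpha\in\ell^{1+1/q}$. We deduce the summability condition of higher order sum rules for arbitrary weights. For a single critical point we obtain a necessary and sufficient condition for every real order, and more generally for every doubling rate of vanishing.
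\end{abstract}

\section{Introduction}

A central question in the theory of orthogonal polynomials on the unit circle is how the size of a measure is reflected in its Verblunsky coefficients; we refer to Simon \cite{OPUC} for background. Let $\D$ be the unit disk and $\T$ its boundary. We write $z=e^{i\theta}$ on $\T$. The notations $|E|$ and $\int_E$ refer to the measure $d\theta/2\pi$, and $\int$ means $\int_\T$. Let $d\mu=w\,d\theta/2\pi+d\mu_s$ be a probability measure on $\T$ with infinite support, and let $\alpha=(\alpha_n)_{n\ge0}$ be its Verblunsky coefficients. Two classical answers are Szeg\H{o}'s theorem,
\begin{equation}\label{szego}
\sum_{n}\log\frac1{1-|\alpha_n|^2}=\int\log\frac1w ,
\end{equation}
and Rakhmanov's theorem \cite{Rakh,MNT}, which says that $\alpha_n\to0$ whenever $w>0$ almost everywhere.

Higher order sum rules explore the range between the two. They ask which sequences $\alpha$ correspond to
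\begin{equation}\label{weighted}
\int H\log w>-\infty ,
\end{equation}
where the weight $H\ge0$ has zeros. The case that has been studied most is
\begin{equation}\label{poly}
H=\prod_{j=1}^K(1-\cos(\theta-\theta_j))^{m_j}
\end{equation}
with positive integers $m_j$. With $(S\alpha)_n=\alpha_{n+1}$, Simon \cite[Section 2.8]{OPUC} conjectured that (\ref{weighted}) is then equivalent to
\begin{equation}\label{simon}
\prod_{j=1}^K(S-e^{-i\theta_j})^{m_j}\alpha\in\ell^2\quad\text{and}\quad\alpha\in\ell^{2\max m_j+2}.
\end{equation}

Simon and Zlato\v{s} \cite{SZ} proved this for $\sum m_j=2$, and Golinskii and Zlato\v{s} \cite{GZ} proved it under the assumption $\alpha\in\ell^4$. Lukic \cite{L1} showed that (\ref{simon}) is not sufficient for two critical points, and proposed stronger conditions. These were studied by Breuer, Simon and Zeitouni \cite{BSZ} with the large deviation method of \cite{GNR}, and were recently shown by Yan \cite{Y2} to be insufficient as well. For $K=1$, Lukic \cite{L2} obtained a conditional result, and Yan \cite{Y1} proved that (\ref{simon}) implies (\ref{weighted}). The converse for $K=1$ is the subject of preprints of Piao \cite{P1,P2}. These results rest on local formulas which require $H$ to be a trigonometric polynomial.

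Less is known when one only controls the size of the set where $w$ is small. There are bounds for $\limsup|\alpha_n|$ in terms of $|\{w=0\}|$ (see \cite[Section 13.4]{OPUC}), and descriptions of the right limits of $\alpha$ \cite{Rem,BRZ}, but these give no rate of decay. Borichev, Kononova and Sodin \cite{BKS} estimate the products $\prod_{k<n}(1-|\alpha_k|^2)$ for densities with deep zeros. We are not aware of an earlier result that gives $\alpha\in\ell^p$, for any finite $p$, from $\log w\in L^q$ with $q<1$.

In this work we prove a version of (\ref{szego}) on an arbitrary measurable set. It determines how fast $\alpha$ must decay in terms of the distribution of $w$, and it applies to (\ref{weighted}) for every weight. We then characterize (\ref{weighted}) for a single critical point of arbitrary real order, where no local formula is available.

\subsection{Review of Khrushchev \cite{Kh} and Yan \cite{Y1}}

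The Schur function $f:\D\to\D$ of $\mu$ is defined by $\frac{1+zf}{1-zf}=\int\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta)$. By Geronimus' theorem \cite[Section 3.1]{OPUC}, its Schur iterates $f_0=f,f_1,\dots$ satisfy
\begin{equation}\label{schur}
f_n=\frac{\alpha_n+zf_{n+1}}{1+\overline{\alpha_n}\,zf_{n+1}} .
\end{equation}
Given $\alpha_0,\dots,\alpha_{n-1}$, every analytic map $\D\to\D$ other than a finite Blaschke product occurs as $f_n$ for exactly one $\mu$. Let $\varphi_n$ be the orthonormal polynomials and $b_n=\varphi_n/\varphi_n^*$. Then $b_n$ is a finite Blaschke product, and $\varphi_n,b_n$ depend only on $\alpha_0,\dots,\alpha_{n-1}$.

\begin{theorem}[Khrushchev \cite{Kh}; see {\cite[Section 9.2]{OPUC}}]
For every $n\ge0$, almost everywhere on $\T$,
\begin{equation}\label{khr}
w=\frac{1-|f_n|^2}{|\varphi_n|^2\,|1-zb_nf_n|^2}.
\end{equation}
\end{theorem}

The next result is used only for Theorem \ref{thm-gem} and its corollary.

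\begin{theorem}[Yan {\cite[Theorem 4]{Y1}}]\label{thm-yan}
Let $m$ be a positive integer. If $(S-1)^m\alpha\in\ell^2$ and $\alpha\in\ell^{2m+2}$, then $\int|1-z|^{2m}\log w>-\infty$.
\end{theorem}

We write $\alpha^N$ for the sequence $\alpha$ with the entries of index $n\geq N$ replaced by zero, and $f^N$ for its Schur function. The first $N$ Taylor coefficients of $f^N$ and $f$ agree, so $f^N\to f$ weakly in $L^2(\T)$.

\subsection{Szeg\H{o}'s inequality on measurable sets}\label{sub-main}

For $0<\lambda\le1$ and $0\le a<1$, let $\psi_\lambda(a)=0$ if $a\le1-\lambda^2$, and otherwise let
\begin{equation}\label{psi}
\psi_\lambda(a)=\lambda\log\frac{\lambda}{y}+(2-\lambda)\log\frac{2-\lambda}{2-y},\qquad y=\frac{1-a}{\lambda}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm-main}
Let $E\subset\T$ be any measurable set with $\lambda=|E|>0$. Then
\begin{equation}\label{main1}
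\sum_{n}\psi_\lambda(|\alpha_n|)\le\int_E\log\frac1{\lambda w}.
\end{equation}
In particular, with $\delta=|\T\setminus E|$,
\begin{equation}\label{main2}
\sum_{n}\big(|\alpha_n|-2\delta\big)_+^2\le\delta+\int_E\log\frac1w .
\end{equation}
\end{theorem}

\begin{remark}
Since $\psi_1(a)=-\log(1-a^2)$, the case $E=\T$ of (\ref{main1}) is the inequality $\le$ in (\ref{szego}). Taking $E=\{w>\varepsilon\}$ and letting $\varepsilon\to0$ gives $\limsup|\alpha_n|\le1-|\{w>0\}|^2$, which contains Rakhmanov's theorem.
\end{remark}

\begin{remark}
If $\alpha_n=\cos(\pi\lambda/2)$ for all $n$, then $\log w$ is integrable on an arc of measure $\lambda$ \cite[Section 1.6]{OPUC}. So the threshold $1-\lambda^2$ has the right order both as $\lambda\to0$ and as $\lambda\to1$, and $2\delta$ in (\ref{main2}) cannot be replaced by $c\delta$ with $c<\pi/2$. We do not determine the exact threshold.
\end{remark}

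Let $(\alpha_n^*)_{n\ge0}$ be the nonincreasing rearrangement of $(|\alpha_n|)$. Varying the set $E$, we obtain Szeg\H{o}'s theorem below $L^1$.

\begin{corollary}\label{cor-Lq}
Let $0<q<1$. If $\log w\in L^q$, then
\begin{equation}\label{lorentz}
\sum_n(n+1)^{q-1}(\alpha_n^*)^{1+q}<\infty ,
\end{equation}
and in particular $\alpha\in\ell^{1+1/q}$.
\end{corollary}

For a bounded weight $H\ge0$, let $H_*(t)=\inf\{y:|\{H\le y\}|>t\}$, $0\le t<1$, be its nondecreasing rearrangement. We set $H_*(t)=H_*(1-)$ for $t\ge1$.

\begin{corollary}\label{cor-H}
For every bounded measurable $H\ge0$,
\[
\sum_n|\alpha_n|^2H_*\big(|\alpha_n|/4\big)\le H_*(1/4)+4\int H\log^+\frac1w .
\]
Thus (\ref{weighted}) implies that the sum on the left is finite.
\end{corollary}

The next theorem shows that both corollaries are sharp.

\begin{theorem}\label{thm-sharp}
Suppose that $\alpha_n\ge0$ is nonincreasing and tends to zero. Then (\ref{lorentz}) implies $\log w\in L^q$. If moreover $H(e^{i\theta})=H_*(|\theta|/\pi)$ for $|\theta|<\pi$, then $\sum_n\alpha_n^2H_*(2\alpha_n)<\infty$ implies (\ref{weighted}).
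\end{theorem}

So (\ref{lorentz}) describes exactly the rearrangements $\alpha^*$ that occur when $\log w\in L^q$. The examples $\alpha_n=\frac12(n+1)^{-b}$, $b>q/(1+q)$, show that the exponent $1+1/q$ cannot be lowered.

\begin{remark}
By the Szeg\H{o} mapping and the Geronimus relations \cite[Section 13.1]{OPUC}, Corollary \ref{cor-Lq} carries over to a measure $v\,dx+d\rho_s$ on $[-2,2]$. If $\int_{-2}^2|\log v|^q(4-x^2)^{-1/2}dx<\infty$, then its Jacobi parameters satisfy $a_n-1,\,b_n\in\ell^{1+1/q}$.
\end{remark}

\subsection{Higher order sum rules}

For the weight (\ref{poly}), with any $K$ and any real $m_j>0$, we have $H_*(t)\ge ct^{2\max m_j}$. By Corollary \ref{cor-H}, the condition $\alpha\in\ell^{2\max m_j+2}$ in (\ref{simon}) is therefore always necessary. When all $m_j=1$, this removes the assumption $\alpha\in\ell^4$ from \cite{GZ}.

Infinite zero sets are covered as well. If the $\varepsilon$-neighborhood of $Z\subset\T$ has measure $O(\varepsilon^{1-d})$ with $d<1$, and $H=\operatorname{dist}(z,Z)^{2s}$, then (\ref{weighted}) implies $\alpha\in\ell^{2+2s/(1-d)}$.

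For one critical point we get a complete characterization.

\begin{theorem}\label{thm-gem}
Let $h:[0,\infty)\to[0,\infty)$ be nondecreasing and not identically zero, and suppose that $h(2t)\le Dh(t)$ for some $D$ and all $t$. Let $H(z)=h(|z-e^{i\theta_1}|)$. Then (\ref{weighted}) holds if and only if
\begin{equation}\label{gem}
\sup_N\int H\,\Big|\sum_{n<N}\alpha_nz^n\Big|^2<\infty
\quad\text{and}\quad
\sum_n|\alpha_n|^2h(|\alpha_n|)<\infty .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor-s}
For every real $s>0$,
\[
\int(1-\cos(\theta-\theta_1))^s\log w>-\infty
\iff(1-e^{i\theta_1}S)^s\alpha\in\ell^2\ \text{ and }\ \alpha\in\ell^{2s+2},
\]
where the power is defined by the binomial series.
\end{corollary}

For integer $s$ this is Simon's conjecture with $K=1$. In that case the implication from right to left is Theorem \ref{thm-yan}, which our proof uses.

Several ideas in the proofs come from earlier work. Optimizing entropy over measures with prescribed first coefficients is the classical maximum entropy principle, and it also underlies \cite{GNR,BSZ}. Semicontinuity of entropy was brought into sum rules by Killip and Simon \cite{KS}. Theorem \ref{thm-sharp} follows the analysis of monotone coefficients in \cite{KLS} in spirit. Fractional weights were built from rational ones for conservation laws in \cite{KT,KVZ}, and the comparison of entropy with local quantities on blocks is due to Bessonov and Denisov \cite{BD}.

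The argument has an entropy part, a Schur algorithm part and a sum rules part. Section \ref{sec-entropy} proves the statements of Subsection \ref{sub-main}; its key step is Lemma \ref{lem-step}. Section \ref{sec-schur} contains estimates for finitely supported sequences. Section \ref{sec-sum} combines them with Corollary \ref{cor-H} to prove Theorem \ref{thm-gem} and Corollary \ref{cor-s}.

\section{Proofs of the entropy part}\label{sec-entropy}

Fix $E$ with $\lambda=|E|>0$, and put $\cI(\mu)=\int_E\log(1/w)$. Since $\int_Ew\le1$, Jensen's inequality gives
\begin{equation}\label{floor}
\cI(\mu)\ge\lambda\log\lambda
\end{equation}
for every $\mu$. We show that a large coefficient always allows us to lower $\cI$ without disturbing the earlier coefficients.

\begin{lemma}\label{lem-step}
Suppose that $\cI(\mu)<\infty$, and let $n\ge0$. There is a probability measure $\tilde\mu$ with infinite support and with the same $\alpha_0,\dots,\alpha_{n-1}$ as $\mu$, such that $\cI(\tilde\mu)\le\cI(\mu)-\psi_\lambda(|\alpha_n|)$.
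\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-step}]
Let $a=|\alpha_n|$. We may assume $a>1-\lambda^2$, since otherwise $\tilde\mu=\mu$ works. Choose $\omega\in\T$ with $\omega\alpha_n=-a$, and define
\[
F=\frac{1+\omega f_n}{1-\omega f_n},\qquad G=\frac{1+\bar\omega zb_n}{1-\bar\omega zb_n}.
\]
Both functions have positive real part in $\D$. Also $G(0)=1$ and $F(0)=x:=\frac{1-a}{1+a}$. From
\[
\Re F=\frac{1-|f_n|^2}{|1-\omega f_n|^2},\qquad
F+G=\frac{2(1-zb_nf_n)}{(1-\omega f_n)(1-\bar\omega zb_n)}
\]
and (\ref{khr}), we get
\begin{equation}\label{wFG}
w=\frac{4}{|\varphi_n|^2|1-\bar\omega zb_n|^2}\cdot\frac{\Re F}{|F+G|^2}.
\end{equation}
For $t>0$, let $\tilde\mu$ be the measure with the same first $n$ coefficients whose $n$th Schur iterate is $\bar\omega(F+t-1)/(F+t+1)$. This function has modulus less than one almost everywhere on $\T$, so it is not a finite Blaschke product. The density of $\tilde\mu$ is given by (\ref{wFG}) with $F+t$ in place of $F$. Therefore
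\begin{equation}\label{gain}
\cI(\mu)-\cI(\tilde\mu)=\int_E\log\Big(1+\frac t{\Re F}\Big)-2\int_E\log\Big|1+\frac t{F+G}\Big| .
\end{equation}

By Fatou's lemma, the integral of the boundary values of a nonnegative harmonic function is at most its value at $0$. We use this twice. First, $\int_E\Re F\le x$. Since $v\mapsto\log(1+t/v)$ is convex and decreasing, Jensen's inequality bounds the first integral in (\ref{gain}) from below by $\lambda\log(1+\lambda t/x)$.

Second, $\Re(F+G)>0$ in $\D$, so $\log|1+t/(F+G)|$ is harmonic and \emph{nonnegative}. Its integral over $E$ is thus at most its integral over $\T$, which is at most $\log(1+t/(1+x))$.

Write $t=(1+x)s$ and $y=(1-a)/\lambda$, so that $y<\lambda$. Since $(1+x)/x=2/(1-a)$, we have shown that
\[
\cI(\mu)-\cI(\tilde\mu)\ge\lambda\log\Big(1+\frac{2s}y\Big)-2\log(1+s).
\]
Take $s=(\lambda-y)/(2-\lambda)$. Then $1+s=\frac{2-y}{2-\lambda}$ and $1+\frac{2s}y=\frac\lambda y\cdot\frac{2-y}{2-\lambda}$, so the right side equals $\psi_\lambda(a)$.
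\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume $\cI(\mu)<\infty$. Fix $N$, and apply Lemma \ref{lem-step} successively with $n=N-1,N-2,\dots,0$. Each step preserves the coefficients of smaller index, so at step $n$ the $n$th coefficient is still the original $\alpha_n$. We arrive at a measure $\nu$ with
\[
\cI(\nu)\le\cI(\mu)-\sum_{n<N}\psi_\lambda(|\alpha_n|).
\]
Applying (\ref{floor}) to $\nu$ and letting $N\to\infty$ gives (\ref{main1}).

For $a>1-\lambda^2$, we use $v(2-v)\le1$ and $1-\lambda^2\le2\delta$ to get
\[
\psi_\lambda(a)=\int_y^\lambda\frac{2(\lambda-v)}{v(2-v)}\,dv\ge(\lambda-y)^2
=\frac{(a-1+\lambda^2)^2}{\lambda^2}\ge(a-2\delta)_+^2 .
\]
For $a\le1-\lambda^2$ both $\psi_\lambda(a)$ and $(a-2\delta)_+$ vanish. Since $-\lambda\log\lambda\le\delta$, (\ref{main2}) follows.
\end{proof}

Let $\Omega$ be the nonincreasing rearrangement of $\log^+(1/w)$ on $(0,1)$. For $0\le\delta<1$, take for $E$ a set of measure $1-\delta$ on which $\log^+(1/w)$ is smallest. Then (\ref{main2}) gives
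\begin{equation}\label{rearr}
\sum_n(|\alpha_n|-2\delta)_+^2\le\delta+\int_\delta^1\Omega(t)\,dt .
\end{equation}
Both corollaries follow from this inequality.

\begin{proof}[Proof of Corollary \ref{cor-H}]
Integrate (\ref{rearr}) over $\delta\in[0,1/4]$ against the measure $dH_*(\delta)$, which has mass $H_*(0)$ at $0$. For $\delta\le|\alpha_n|/4$ the $n$th term is at least $|\alpha_n|^2/4$. Hence
\[
\frac14\sum_n|\alpha_n|^2H_*(|\alpha_n|/4)\le\frac14H_*(1/4)+\int_0^1H_*(t)\Omega(t)\,dt .
\]
By the Hardy--Littlewood rearrangement inequality, the last integral is at most $\int H\log^+(1/w)$. The final assertion holds because $H\log^+w\le Hw$ is integrable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Lq}]
For $j\ge1$ let $N_j=\#\{n:|\alpha_n|>2^{-j}\}$. We have $N_j^q\asymp\sum_{n<N_j}(n+1)^{q-1}$. Exchanging the order of summation shows that (\ref{lorentz}) is equivalent to
\begin{equation}\label{dyadic}
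\sum_{j\ge1}2^{-j(1+q)}N_j^q<\infty .
\end{equation}
Taking $\delta=2^{-j-2}$ in (\ref{rearr}) gives $4^{-j-1}N_j\le1+\sum_{i=1}^{j+2}2^{-i}\Omega(2^{-i})$. Since $q<1$, the sum in (\ref{dyadic}) is at most
\[
C\sum_{j\ge1}2^{-j(1-q)}\Big(1+\sum_{i=1}^{j+2}2^{-iq}\Omega(2^{-i})^q\Big)
\le C+C\sum_{i\ge1}2^{-i}\Omega(2^{-i})^q\le C+C\int_0^1\Omega(t)^q\,dt ,
\]
which is finite. Finally, (\ref{lorentz}) and monotonicity give $\alpha_n^*\le C(n+1)^{-q/(1+q)}$. Hence $(\alpha_n^*)^{1+1/q}\le C(n+1)^{q-1}(\alpha_n^*)^{1+q}$, and $\alpha\in\ell^{1+1/q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
We claim that for almost every $|\theta|<\pi$,
\begin{equation}\label{pointwise}
\log^+\frac1{w}\le C+C\sum_{n:\ \alpha_n>|\theta|/2\pi}\alpha_n ,
\end{equation}
where $C$ depends only on $\alpha_0$.

Suppose first that $\alpha$ has finite support, and fix $z\in\T\setminus\{1\}$. Let $\rho$ be the hyperbolic distance in $\D$, with $\rho(\zeta,0)=\log\frac{1+|\zeta|}{1-|\zeta|}$. By (\ref{schur}), $f_n=T_{\alpha_n}(f_{n+1})$, where $T_a(\zeta)=\frac{a+z\zeta}{1+az\zeta}$ is an isometry. A fixed point $p$ of $T_a$ solves
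\[
p=\frac a{1-z}\,(1-zp^2).
\]
For $0\le a\le|1-z|/4$, the right side is a contraction of the disk $|p|\le1/2$ with constant $1/4$. So there is a fixed point $p(a)$ in this disk, with $p(0)=0$ and $|p(a)-p(a')|\le2|a-a'|/|1-z|$.

Let $n_0$ be the first index with $\alpha_{n_0}\le|1-z|/4$. For $n\ge n_0$,
\[
\rho(f_n,p(\alpha_n))=\rho(f_{n+1},p(\alpha_n))\le\rho(f_{n+1},p(\alpha_{n+1}))+C\,\frac{\alpha_n-\alpha_{n+1}}{|1-z|}.
\]
Summing over $n\ge n_0$ gives $\rho(f_{n_0},0)\le C$. For $n<n_0$ we use $\rho(f_n,0)\le\rho(f_{n+1},0)+\rho(\alpha_n,0)$. Since $|1-z|\ge2|\theta|/\pi$, the distance $\rho(f,0)$ is at most the right side of (\ref{pointwise}).

For general $\alpha$, this gives a pointwise bound on $|f^N|$ which is independent of $N$, and the bound passes to the weak limit $f$. By (\ref{khr}) with $n=0$, we have $\log(1/w)\le\rho(f,0)+\log4$. This proves (\ref{pointwise}).

The sum in (\ref{pointwise}) is at most $\sum_j2^{1-j}N_j$, taken over those $j\ge1$ with $2^{1-j}>|\theta|/2\pi$. We raise this to the power $q$ term by term and integrate. The result is finite by (\ref{dyadic}), which proves the first assertion. For the second, the set $\{|\theta|/2\pi<\alpha_n\}$ has measure at most $2\alpha_n$, and $H\le H_*(2\alpha_n)$ on it. Multiply (\ref{pointwise}) by $H$ and integrate.
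\end{proof}

\section{Proofs of the Schur algorithm part}\label{sec-schur}

It is convenient to replace $\log(1/w)$ by the nonnegative function $u_\alpha=-\log(1-|f|^2)$ on $\T$. The first lemma justifies this, and reduces matters to finitely supported sequences.

\begin{lemma}\label{lem-trunc}
Let $H\ge0$ be bounded. Then (\ref{weighted}) holds if and only if $\int Hu_\alpha<\infty$, and this holds if and only if $\sup_N\int Hu_{\alpha^N}<\infty$. These conditions do not depend on any finite number of the $\alpha_n$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-trunc}]
If $g$ is analytic in $\D$ and $|g|\le1$, then $\log|1-zg|^2$ is at most $\log4$ and has nonnegative mean on $\T$. So its $L^1$ norm is at most $2\log4$. By (\ref{khr}) with $n=0$, we have $\log(1/w)=u_\alpha+\log|1-zf|^2$, and the first equivalence follows.

Formula (\ref{khr}) with $n=N$, applied to $\alpha$ and to $\alpha^N$, shows that
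\[
u_\alpha-u_{\alpha^N}\ge\log|1-zb_Nf_N|^2-\log|1-zf|^2+\log|1-zf^N|^2 .
\]
Hence $\int Hu_{\alpha^N}\le\int Hu_\alpha+6\log4\,\|H\|_\infty$. Conversely, on the set $\{g\in L^2:|g|\le1\}$ the functional $-\int H\log(1-|g|^2)$ is convex, and it is lower semicontinuous by Fatou's lemma. It is therefore weakly lower semicontinuous, and $\int Hu_\alpha\le\liminf\int Hu_{\alpha^N}$.

The last assertion follows from the identity
\begin{equation}\label{onestep}
1-|f_n|^2=\frac{(1-|\alpha_n|^2)(1-|f_{n+1}|^2)}{|1+\overline{\alpha_n}zf_{n+1}|^2}\quad\text{on }\T ,
\end{equation}
which shows that changing finitely many coefficients changes $u_\alpha$ by a bounded function.
\end{proof}

In the rest of this section, sequences are finitely supported and indexed by $\Z$. We define $f_n$ by (\ref{schur}), with $f_n=0$ to the right of the support. We put $u_\alpha=-\log(1-|f_n|^2)$ for any $n$ to the left of the support. By (\ref{onestep}),
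\begin{equation}\label{ulambda}
u_\alpha=\sum_n\log\frac1{1-|\alpha_n|^2}+2\Re\Lambda_\alpha,\qquad
\Lambda_\alpha(z)=\sum_n\log\big(1+\overline{\alpha_n}zf_{n+1}(z)\big).
\end{equation}
The function $\Lambda_\alpha$ is analytic near $\overline\D$ and vanishes at $0$. We fix an integer $m\ge1$; the constants $C$ in this section depend only on $m$.

We first turn Theorem \ref{thm-yan} into an inequality. Let
\[
\cP(\beta)=\int|1-z|^{2m}u_\beta,\qquad
\cN(\beta)=\|(1-S)^m\beta\|_2^2+\|\beta\|_{2m+2}^{2m+2}.
\]

\begin{lemma}\label{lem-yan}
There is $\varepsilon_0>0$ such that $\cP(\beta)\le C\cN(\beta)$ whenever $\|\beta\|_\infty\le\varepsilon_0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-yan}]
The first $m$ Taylor coefficients of $f_{n+1}$ are polynomials without constant term in $\beta_{n+1},\dots,\beta_{n+m}$ and their conjugates. By (\ref{ulambda}), both $\cP$ and $\cN$ therefore have the form $\sum_nG(\beta_n,\dots,\beta_{n+m})$, where $|G(x)|\le C\|x\|_\infty^2$ for $\|x\|_\infty\le1/2$. So they are additive over pieces separated by $m$ zeros. Moreover, cutting $\beta$ into $k$ consecutive pieces changes their total by at most $Ck\|\beta\|_\infty^2$.

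Suppose that the lemma fails. Let $j$ be large and $\varepsilon=2^{-j}$. There is $\beta$ with $\|\beta\|_\infty\le\varepsilon$ and $\cP(\beta)>4^j\cN(\beta)$. Replacing $\beta$ by several separated copies of itself, we may assume $\cN(\beta)\ge\varepsilon$.

Each term of $\cN(\beta)$ is at most $C\varepsilon^2\le\varepsilon$. So we can partition $\Z$ into $k$ intervals, on each of which these terms add up to between $\varepsilon$ and $3\varepsilon$. Then $\cP(\beta)>4^j\varepsilon k=2^jk$. Hence the restriction $\beta^{(j)}$ of $\beta$ to one of the intervals satisfies
\[
\cP(\beta^{(j)})\ge2^j-C\varepsilon^2\ge1,\qquad\cN(\beta^{(j)})\le3\varepsilon+C\varepsilon^2\le2^{2-j}.
\]
Place the $\beta^{(j)}$ one after another on the half-line, separated by $m$ zeros. The resulting sequence $\alpha$ satisfies the hypotheses of Theorem \ref{thm-yan}, but $\sup_N\cP(\alpha^N)=\infty$. This contradicts Lemma \ref{lem-trunc}.
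\end{proof}

Next we introduce rational weights. For $\delta\in\{2^{-1},2^{-2},\dots\}$ and $r=1-\delta$, let $H_\delta=|(1-z)/(1-rz)|^{2m}$ on $\T$. Since $|1-rz|^2=\delta^2+r|1-z|^2$, we have
\begin{equation}\label{Hdelta}
H_\delta\asymp\min(1,|1-z|/\delta)^{2m},\qquad H_\delta\le\delta^{-2m}|1-z|^{2m}.
\end{equation}
With $\hat\alpha(z)=\sum_n\alpha_nz^n$, define
\[
\cE_\delta(\alpha)=\int H_\delta u_\alpha,\qquad
Q_\delta(\alpha)=\int H_\delta|\hat\alpha|^2,\qquad
M_\delta(\alpha)=\sum_n|\alpha_n|^2\min(1,|\alpha_n|/\delta)^{2m}.
\]
On $\T$ we have $H_\delta=\big(\frac{-(1-z)^2}{(1-rz)(z-r)}\big)^m$. This function has its only pole in $\overline\D$ at $r$, and it is bounded by $C$ on the circle $|z-r|=\delta/2$. Moving the contour to that circle gives
\begin{equation}\label{contour}
\Big|\int H_\delta\Lambda\Big|\le C\delta\sup_{|z|\le1-\delta/2}|\Lambda(z)|
\end{equation}
for every $\Lambda$ which is analytic near $\overline\D$ and vanishes at $0$.

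Divide $\Z$ into the \emph{blocks} $J_i=[i/\delta,(i+1)/\delta)$. Let $[x]_p$ be the $\ell^p$ norm of the sequence $(\sum_{n\in J_i}|x_n|)_i$, and let $\langle x\rangle_p$ be the $\ell^p$ norm of $(\max_{n\in J_i}|x_n|)_i$. We have
\[
[xy]_p\le[x]_{p_1}\langle y\rangle_{p_2}\quad\Big(\frac1p=\frac1{p_1}+\frac1{p_2}\Big),\qquad
\langle Sx\rangle_p\le2\langle x\rangle_p,\qquad[x]_2^2\le\delta^{-1}\|x\|_2^2 .
\]
The following lemma shows that $\cE_\delta$ behaves like $Q_\delta$ when every block is small.

\begin{lemma}\label{lem-hess}
There is $\eta_0\in(0,1/12]$ such that, if $[\beta]_\infty,[\gamma]_\infty\le\eta\le\eta_0$, then
\begin{align*}
\cE_\delta(\beta+\gamma)&\le2\cE_\delta(\beta)+2Q_\delta(\gamma)+C\eta^2\|\gamma\|_2^2,\\
Q_\delta(\gamma)&\le2\cE_\delta(\beta+\gamma)+2\cE_\delta(\beta)+C\eta^2\|\gamma\|_2^2 .
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-hess}]
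Let $\alpha=\beta+t\gamma$ with $-1\le t\le1$, and denote $t$-derivatives by dots. Fix $|z|\le1-\delta/2$, and write $\mathbf f=(f_n(z))_{n\in\Z}$. Since $|z|^{1/\delta}\le e^{-1/2}$, the operator $R=(1-zS)^{-1}=\sum_{k\ge0}z^kS^k$ satisfies $\langle Rx\rangle_p\le C[x]_p$. The recursion (\ref{schur}) can be written as
\[
\mathbf f=R\alpha-e,\qquad e=R(z\,\bar\alpha\,\mathbf f\,S\mathbf f),
\]
where products are taken entrywise. Since $|f_n|\le1$, this gives $\langle\mathbf f\rangle_\infty\le C\eta$. Differentiating once and twice, we get
\[
\langle\dot e\rangle_2\le C\eta^2\big([\gamma]_2+\langle\dot{\mathbf f}\rangle_2\big),\qquad
\langle\ddot e\rangle_1\le C\eta\big([\gamma]_2+\langle\dot{\mathbf f}\rangle_2\big)^2+C\eta^2\langle\ddot{\mathbf f}\rangle_1 .
\]
All these norms are finite, because $f_n=zf_{n+1}$ to the left of the support. Now $\dot{\mathbf f}=R\gamma-\dot e$ and $\ddot{\mathbf f}=-\ddot e$. So for small $\eta_0$,
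\begin{equation}\label{derivs}
\langle\dot{\mathbf f}\rangle_2\le C[\gamma]_2,\qquad
\langle\dot e\rangle_2\le C\eta^2[\gamma]_2,\qquad
\langle\ddot{\mathbf f}\rangle_1=\langle\ddot e\rangle_1\le C\eta[\gamma]_2^2 .
\end{equation}

Put $\Lambda^0_\alpha=\sum_n\sum_{k\ge1}\overline{\alpha_n}\alpha_{n+k}z^k$, so that $|\hat\alpha|^2=\|\alpha\|_2^2+2\Re\Lambda^0_\alpha$ on $\T$. With $x=z\bar\alpha S\mathbf f$, we have
\[
\Lambda_\alpha-\Lambda^0_\alpha=-z\sum_n\overline{\alpha_n}e_{n+1}+\sum_n\big(\log(1+x_n)-x_n\big).
\]
By (\ref{derivs}), the second derivative of the first sum is at most $C\eta^2[\gamma]_2^2$ in modulus. That of the second sum is at most $C(\|\dot x\|_2^2+\|x\|_\infty\|\ddot x\|_1)$. This has the same bound, since
\[
\|x\|_\infty\le C\eta^2,\qquad\|\dot x\|_2\le[\dot x]_2\le C\eta[\gamma]_2,\qquad\|\ddot x\|_1\le C[\gamma]_2^2 .
\]
Also, the second derivative of $\sum_n(-\log(1-|\alpha_n|^2)-|\alpha_n|^2)$ is $O(\eta^2\|\gamma\|_2^2)$. Let $\phi(t)=\cE_\delta(\beta+t\gamma)$. By (\ref{ulambda}), (\ref{contour}) and $\delta[\gamma]_2^2\le\|\gamma\|_2^2$, we conclude that
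\[
\phi''(t)=2Q_\delta(\gamma)+O(\eta^2\|\gamma\|_2^2),\qquad-1\le t\le1 .
\]
The two inequalities follow by applying this to $\phi(1)-2\phi(0)+\phi(-1)$ and to $\phi(1)-2\phi(\frac12)+\phi(0)$, because $\phi(-1)\ge0$ and $\phi(\frac12)\ge0$.
\end{proof}

Blocks that are not small can be removed at a cost controlled by $M_\delta$.

\begin{lemma}\label{lem-blocks}
Let $\|\alpha\|_\infty\le1/2$ and $0<\eta\le\eta_0$. Call a block $J$ bad if $\sum_J|\alpha_n|>\eta$, and let $\alpha'$ be $\alpha$ with all bad blocks replaced by zeros. Then
\[
\|\alpha-\alpha'\|_2^2+|\cE_\delta(\alpha)-\cE_\delta(\alpha')|\le C_\eta M_\delta(\alpha).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-blocks}]
For a bad block $J$, let $J'=\{n\in J:|\alpha_n|>\eta\delta/2\}$. The entries outside $J'$ contribute at most $\eta/2$ to $\sum_J|\alpha_n|$. Hence
\[
\eta<\sum_J|\alpha_n|\le2\sum_{J'}|\alpha_n|\le\frac4{\eta\delta}\sum_{J'}|\alpha_n|^2,\qquad
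\sum_J|\alpha_n|^2\le3\sum_{J'}|\alpha_n|^2 .
\]
If $B$ is the number of bad blocks, it follows that
\begin{equation}\label{badcount}
\delta B+\delta\|\alpha-\alpha'\|_1+\|\alpha-\alpha'\|_2^2\le C_\eta M_\delta(\alpha).
\end{equation}

Let $f_n'$ be the iterates for $\alpha'$, and let $|z|\le1-\delta/2$. If $n$ is not in a bad block, (\ref{schur}) gives
\[
|f_n-f_n'|\le|z|\,\frac{1+|\alpha_n|}{1-|\alpha_n|}\,|f_{n+1}-f_{n+1}'|\le|z|e^{3|\alpha_n|}|f_{n+1}-f_{n+1}'| .
\]
Over a block which is not bad, these factors multiply to at most $e^{-1/2+3\eta}\le e^{-1/4}$. Suppose that $J_i$ is not bad, and that $J_{i+k}$ is the first bad block to its right. Then $|f_{n+1}-f'_{n+1}|\le Ce^{-k/4}$ for $n\in J_i$. If there is no bad block to the right, the difference vanishes.

Thus the blocks which are not bad contribute at most $CB$ to $|\Lambda_\alpha-\Lambda_{\alpha'}|$. The bad blocks contribute at most $C\|\alpha-\alpha'\|_1$. The lemma now follows from (\ref{ulambda}), (\ref{contour}) and (\ref{badcount}).
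\end{proof}

\section{Proofs of the sum rules part}\label{sec-sum}

The plan is to write $H$ as a superposition of the weights $H_\delta$, and to sum the following estimates over $\delta$. The term $M_\delta$ will then be controlled by Corollary \ref{cor-H}.

\begin{lemma}\label{lem-scale}
Let $\alpha$ be finitely supported with $\|\alpha\|_\infty\le1/2$. There is $\kappa_0>0$, depending only on $m$, such that for all $\kappa=2^{-k}\le\kappa_0$ and $\delta=2^{-j}\le1/2$,
\begin{align}
\cE_\delta(\alpha)&\le CQ_\delta(\alpha)+CM_\delta(\alpha),\label{upper}\\
Q_\delta(\alpha)&\le C\cE_\delta(\alpha)+C\kappa^{2m}Q_{\kappa\delta}(\alpha)+C_\kappa M_\delta(\alpha).\label{lower}
\end{align}
Here $C$ depends only on $m$, and $C_\kappa$ only on $m$ and $\kappa$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem-scale}]
Let $\eta=\kappa^m$, and let $\alpha'$ be given by Lemma \ref{lem-blocks}, so that $[\alpha']_\infty\le\eta$. We split $\alpha'$ into low and high frequencies. Put
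\[
A=\kappa\delta\sum_{0\le l<1/(\kappa\delta)}S^l,\qquad W=1-(1-A^m)^m,\qquad\beta=W\alpha',\qquad\gamma=\alpha'-\beta .
\]
The Fourier multiplier $\sigma$ of $A$ satisfies $|\sigma|\le\min(1,2\kappa\delta/|1-z|)$ and $|1-\sigma|\le\min(2,|1-z|/(\kappa\delta))$. By (\ref{Hdelta}),
\begin{equation}\label{filter}
\|\gamma\|_2^2\le CQ_{\kappa\delta}(\alpha'),\qquad
\|(1-S)^m\beta\|_2^2\le C(\kappa\delta)^{2m}Q_{\kappa\delta}(\alpha').
\end{equation}

If $[x]_\infty\le\eta$, then $\|Ax\|_\infty\le\kappa\delta(1/\kappa+1)\eta\le2\eta\delta$. Since $W$ is a polynomial in $A$ without constant term, $\|Wx\|_\infty\le C\eta\delta$. In particular,
\[
\|\beta\|_\infty\le C\eta\delta,\qquad[\beta]_\infty\le C\eta,\qquad[\gamma]_\infty\le C\eta .
\]
We choose $\kappa_0$ so small that Lemmas \ref{lem-yan}, \ref{lem-hess} and \ref{lem-blocks} apply.

Write $\alpha'=x+y$, where $x$ consists of the entries of modulus at most $\delta$. The norm of $W$ on every $\ell^p$ is at most $2^m$, so
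\[
\|\beta\|_{2m+2}^{2m+2}\le C\|x\|_{2m+2}^{2m+2}+C\|Wy\|_\infty^{2m}\|y\|_2^2\le C\delta^{2m}M_\delta(\alpha).
\]
Set $X=\kappa^{2m}Q_{\kappa\delta}(\alpha')+M_\delta(\alpha)$. The last bound, (\ref{filter}), (\ref{Hdelta}) and Lemma \ref{lem-yan} give
\[
\cE_\delta(\beta)+Q_\delta(\beta)\le C\delta^{-2m}\cN(\beta)\le CX,\qquad\eta^2\|\gamma\|_2^2\le CX .
\]
Since $Q_\delta$ is a nonnegative quadratic form, Lemma \ref{lem-hess} now yields
\[
\cE_\delta(\alpha')\le4Q_\delta(\alpha')+CX,\qquad Q_\delta(\alpha')\le4\cE_\delta(\alpha')+CX .
\]
We have $Q_\delta(\alpha-\alpha')+Q_{\kappa\delta}(\alpha-\alpha')\le C\|\alpha-\alpha'\|_2^2$. So by Lemma \ref{lem-blocks} we may replace $\alpha'$ by $\alpha$ throughout, at the cost of absolute factors and a term $C_\kappa M_\delta(\alpha)$. The second inequality becomes (\ref{lower}). For (\ref{upper}), fix one admissible $\kappa$ in the first inequality, and note that $\kappa^{2m}Q_{\kappa\delta}\le CQ_\delta$ by (\ref{Hdelta}).
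\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gem}]
Rotating $\mu$ replaces $\alpha_n$ by $e^{i(n+1)\theta_1}\alpha_n$, so we may assume $\theta_1=0$. We may also take $h$ constant on $[2,\infty)$. Note that $h>0$ on $(0,\infty)$. If $h(0+)>0$, the theorem is a consequence of (\ref{szego}), so we assume $h(0+)=0$. Constants may now depend on $h$.

Choose $m$ with $4^m>D$, and let $c_j=h(2^{-j})-h(2^{-j-1})\ge0$ for $j\ge1$. We claim that
\begin{equation}\label{superpose}
\sum_{j\ge1}c_j\min(1,2^jt)^{2m}\asymp h(t),\qquad t>0 .
\end{equation}
Indeed, let $2^{-i}\le t<2^{1-i}$ with $i\ge1$. The terms with $j\ge i$ add up to $h(2^{-i})\asymp h(t)$. The others add up to at most $h(2^{-i})\sum_{j<i}D^{i-j}4^{m(j-i+1)}\le Ch(t)$. For $t\ge1$ the left side equals $h(1/2)\asymp h(t)$.

Let $\alpha$ be finitely supported with $\|\alpha\|_\infty\le1/2$. Multiply (\ref{upper}) and (\ref{lower}) with $\delta=2^{-j}$ by $c_j$, and sum over $j$. By (\ref{Hdelta}) and (\ref{superpose}), for $\kappa=2^{-k}$,
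\[
\kappa^{2m}\sum_jc_jQ_{\kappa2^{-j}}(\alpha)\le C4^{-mk}\int h(2^k|1-z|)\,|\hat\alpha|^2\le C(D4^{-m})^k\int H|\hat\alpha|^2 .
\]
For a fixed large $k$, this term is absorbed by the left side of the summed inequality (\ref{lower}). We obtain
\begin{align}
\int Hu_\alpha&\le C\int H|\hat\alpha|^2+C\sum_n|\alpha_n|^2h(|\alpha_n|),\label{fin1}\\
\int H|\hat\alpha|^2&\le C\int Hu_\alpha+C\sum_n|\alpha_n|^2h(|\alpha_n|).\label{fin2}
\end{align}

Now let $\alpha$ be arbitrary. We have $H_*(t)\ge h(t)$ for $0\le t<1$, and $h(t/4)\ge D^{-2}h(t)$. So by Corollary \ref{cor-H}, (\ref{weighted}) implies the second condition in (\ref{gem}). In both directions of the theorem we may therefore assume that $\sum_n|\alpha_n|^2h(|\alpha_n|)<\infty$, and then $\alpha_n\to0$.

Neither (\ref{weighted}) nor (\ref{gem}) depends on finitely many coefficients, so we may assume $\|\alpha\|_\infty\le1/2$. Apply (\ref{fin1}) and (\ref{fin2}) to $\alpha^N$. They show that $\sup_N\int Hu_{\alpha^N}$ is finite if and only if the first condition in (\ref{gem}) holds. Lemma \ref{lem-trunc} finishes the proof.
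\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-s}]
Again let $\theta_1=0$, and apply Theorem \ref{thm-gem} with $h(t)=t^{2s}$. The second condition in (\ref{gem}) says that $\alpha\in\ell^p$ with $p=2s+2$, and we assume this. Extend $\alpha$ by zero to $n<0$. The integral in (\ref{gem}) is then $\|(1-S)^s\alpha^N\|_{\ell^2(\Z)}^2$.

The coefficients of $(1-z)^s=\sum_kd_kz^k$ are $O(k^{-1-s})$. By H\"older's inequality, for all $n$ and all $l\ge1$,
\[
\sum_{k\ge l}|d_k||\alpha_{n+k}|\le C\|\alpha\|_p\,l^{-s-1/p}.
\]
Consequently $((1-S)^s\alpha^N)_n$ is $O(|n|^{-s-1/p})$ for $n<0$, and it vanishes for $n\ge N$. For $0\le n<N$, it differs from $((1-S)^s\alpha)_n$ by $O((N-n)^{-s-1/p})$. Since $s+1/p>1/2$, we get
\[
\|(1-S)^s\alpha^N\|_{\ell^2(\Z)}=\|(1-S)^s\alpha\|_{\ell^2([0,N))}+O(1)
\]
uniformly in $N$. So the first condition in (\ref{gem}) is equivalent to $(1-S)^s\alpha\in\ell^2$.
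\end{proof}

\end{document}
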